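\documentclass[12pt,a4paper]{article}

\usepackage{lmodern}
\usepackage[top=2cm, bottom=2cm, left=2cm, right=2cm]{geometry}
\usepackage{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarksnumbered=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Autgp}[1]{\mathbf{Aut}_{#1}}
\newcommand{\kb}{{\overline{k}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
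\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\gb}{\overline{\mathfrak{g}}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\pgl}{\mathfrak{pgl}}
\newcommand{\slt}{\mathfrak{sl}_2}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Fr}{Fr}

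\title{Non-reduced automorphism groups of varieties\\ over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a connected algebraic group, not necessarily smooth, acting faithfully on a variety of dimension $n$ over a field of characteristic $p$. For $p \geq n+4$ we classify the quotients of such groups by their solvable radical: they lie between a semisimple group and its Frobenius kernel, and the semisimple groups which occur are the same as in characteristic zero. The bound on $p$ is optimal for every $p \geq 5$. For every $n$ and every $p \geq 5$, we prove that the Lie algebra of $G$ has dimension at most $n(n+2)$ modulo its radical. As an application we compute the connected automorphism group scheme of a family of almost homogeneous curves.
\end{abstract}


\section{Introduction}

The dimension of a variety limits its symmetries. Over the complex numbers, a connected algebraic group acting faithfully on a variety of dimension $n$ may have an arbitrarily large radical, but its semisimple quotient acts faithfully on a flag variety of dimension at most $n$. In particular this quotient has dimension at most $n(n+2)$, a bound which goes back to Sophus Lie and is attained on the projective space.

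\bigskip
In characteristic $p>0$ the natural objects are group schemes, since the neutral component $\Autgp{X}^\circ$ of the automorphism group scheme of a proper variety $X$ is often non-reduced. The classical arguments then break down for several reasons. First, there are new simple groups, attached to the Witt algebra and to the other Lie algebras of Cartan type. These are by their very definition algebras of vector fields, on non-reduced schemes of small embedding dimension. Second, a Lie algebra without solvable ideals need not be a sum of simple ideals, and the radical of $\Lie(G)$ need not be stable under $G$. Finally, over an imperfect field the geometric radical need not be defined over the base field.

\bigskip
If the dimension of $X$ is not prescribed then nothing can be said, for Michel Brion and Stefan Schr\"oer showed in \cite{BS} that every connected algebraic group is of the form $\Autgp{X}^\circ$. In a given dimension, the known results mostly concern curves or special classes of groups. Bruno Laurent classified in \cite{LAU} the faithful actions of \emph{smooth} connected groups on seminormal curves over an arbitrary field, and asked for the automorphism group schemes of the projective curves so obtained. Enrico Bombieri and David Mumford had computed this group scheme for the cuspidal cubic in \cite{BM}, and Cesar Hilario and Schr\"oer extended their result to a hierarchy of curves in \cite{HS}. Brion studied actions of finite group schemes on curves in \cite{BRI_curves}, and Bianca Gouthier studied rational actions of commutative infinitesimal groups in \cite{GOU}.

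The work closest to ours is due to Schr\"oer and Nikolaos Tziolas. They proved in \cite[Th. 12.1]{ST} that if the global vector fields of $X$ span a foliation of rank at most $1$, then the Frobenius kernel of $\Autgp{X}$ is that of $\SL_2$, $\G_a^m$ or $\G_a^m \rtimes \G_m$; see also their sequel \cite{ST2} on surfaces. Their proof rests on the list of subalgebras of the Witt algebra. We know of no comparable result in higher rank.

\bigskip
Our aim is to determine the semisimple part of an arbitrary connected group scheme acting on a variety of given dimension. For a simple adjoint group $S$ over an algebraically closed field, let $d(S)$ be the smallest dimension of a flag variety of $S$ other than a point:
\[
\begin{array}{c|cccccccc}
S & A_l & B_l,\ C_l \ (l \geq 2) & D_l \ (l \geq 4) & G_2 & F_4 & E_6 & E_7 & E_8 \\ \hline
d(S) & l & 2l-1 & 2l-2 & 5 & 15 & 16 & 27 & 57
\end{array}
\]
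For a semisimple adjoint group $S$ over a field $k$, we let $d(S)$ be the sum of these numbers over the simple factors of $S_\kb$, and we denote by $S_{(1)}$ the Frobenius kernel of $S$.

\begin{theorem}\label{th_structure}
Let $X$ be a variety of dimension $n \geq 1$ over a field $k$ of characteristic $p \geq n+4$, and $G$ a connected algebraic group acting faithfully on $X$.
\begin{enumerate}
\item The group $G$ has a largest solvable normal subgroup $R$, and $R_\kb$ is the largest solvable normal subgroup of $G_\kb$.
\item There exists a semisimple adjoint group $S$ over $k$ such that $S_{(1)} \subseteq G/R \subseteq S$.
\item We have $d(S) \leq n$. If equality holds then $R$ is finite, \'etale and central.
\end{enumerate}
Conversely, if $k$ is algebraically closed and $d(S) \leq n$, then every connected subgroup of $S$ containing $S_{(1)}$ has no non-trivial solvable normal subgroup and acts faithfully on a smooth projective variety of dimension $n$.

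The assumption on $p$ is optimal: for every $p \geq 5$ and every $n \geq p-3$, the second assertion fails for some $X$ and $G$.
\end{theorem}

The bound on $p$ involves no numerical invariant of $X$ other than its dimension, and $X$ need not be normal or proper. The theorem does not say that $G$ is smooth: every variety of positive dimension has a faithful rational action of $\alpha_p^m$ for all $m$ (see \cite[Sect. 3]{BRI_curves}), and $G/R$ is itself often non-reduced.

\bigskip
When $p$ is small compared with $n$, the exotic simple groups do occur. Lie's bound nevertheless remains true.

\begin{theorem}\label{th_bound}
Let $X$ be a variety of dimension $n \geq 1$ over a field $k$ of characteristic $p>0$, and $G$ a connected algebraic group acting faithfully on $X$. Let $\fr$ be the largest $G$-stable solvable ideal of $\fg = \Lie(G)$.
\begin{enumerate}
\item If $p \geq 5$ then $\dim \fg/\fr \leq n(n+2)$, and equality implies $\fg_\kb \simeq \pgl_{n+1}$.
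\item If $p=3$ then $\dim \fg/\fr \leq n\binom{n+2}{2}$. If $p=2$ then $\dim \fg/\fr \leq n\binom{n+3}{3}$.
\item If $p$ is odd then the kernel of $G \to \GL(\fg/\fr)$ is the largest solvable normal subgroup of $G$, and its Lie algebra is $\fr$.
\end{enumerate}
\end{theorem}

In both theorems, our proofs allow one to replace $n$ with the rank of the foliation spanned by $\fg$ in the assertions about $G$. Thus they extend the semisimple part of the theorem of Schr\"oer and Tziolas to any rank, any height and any base field. For surfaces we obtain the list of the simple infinitesimal subgroups of the plane Cremona group (Corollary \ref{cor_surfaces}). For curves we obtain the following partial answer to Laurent's question.

\begin{theorem}\label{th_curves}
Let $k$ be a field of characteristic $p \geq 5$.
\begin{enumerate}
\item If a connected algebraic group $G$ acts faithfully on a curve, then either $G$ is solvable, or $G$ is a central extension, by a finite \'etale group, of a subgroup of a form of $\PGL_{2,k}$ containing its Frobenius kernel.
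\item Let $P(x) = x + a_1x^p + \cdots + a_mx^{p^m}$ with $m \geq 1$ and $a_m \notin k^p$. Let $s>m$ and $b \in k$, and let $C$ be the regular completion of the curve $y^{p^s} = b + P(x)$. Then there is an exact sequence
\[ 1 \to \ker P \to \Autgp{C}^\circ \to Q \to 1, \]
where $Q \subseteq \PGL_{2,k}$ consists of the homographies $y \mapsto \dfrac{\alpha y + \beta}{\gamma y + \delta}$ with $\gamma^{p^{s-m}}=0$ and $\alpha^{p^s} = \delta^{p^s}$.
\end{enumerate}
\end{theorem}

The affine curves in the second assertion are torsors under non-trivial forms of $\G_{a,k}$, in the normal form of Peter Russell \cite{RUS}. So the automorphism group scheme of the completion of such a torsor can be non-solvable. We do not determine the solvable radical in general, even for curves, and we do not know whether the bound $n(n+2)$ holds in characteristic $3$.

\bigskip
The proofs rest on the following observation. Because $X$ is reduced, any linear construction performed on the generic stabilizer spans an ideal of $\fg$, and the constant elements which it contains also form an ideal. This is related to the disappearance of subalgebras under twisting used in \cite{ST}. In Section \ref{sect_stabilizer} we combine it with the sandwich elements of Alexei Kostrikin \cite{KOS}, and show that vector fields vanishing to high order at the generic point belong to the radical. The filtration by the order of vanishing is the classical one (see \cite{KN}). In Section \ref{sect_bound} we deduce Theorem \ref{th_bound}, using only the theory of reductive groups. In Section \ref{sect_structure} we prove Theorem \ref{th_structure}. There we adapt Richard Block's analysis of differentiably simple algebras \cite{BLO}, and we use one consequence of the classification of simple modular Lie algebras, stated as Theorem \ref{th_classification}. Section \ref{sect_small} treats curves and surfaces.

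\paragraph*{Notations and conventions.} We fix a field $k$ of characteristic $p>0$, an algebraic closure $\kb$ and the separable closure $k_s \subseteq \kb$. Extension of scalars is denoted by a subscript. Varieties are separated, of finite type and geometrically integral. Algebraic groups are group schemes of finite type, not assumed smooth or affine, and subgroups are closed subgroup schemes. An action is faithful if its scheme-theoretic kernel is trivial. We write $\Fr^m$ for the $m$th relative Frobenius morphism and $G_{(m)}$ for its kernel on a group $G$. Our reference for group schemes is \cite{DG}.

Lie algebras are finite-dimensional. Ideals and subalgebras are not assumed to be stable under a $p$-map, and $\rad \fa$ is the largest solvable ideal of $\fa$. The Witt algebra is $\fw = \Der(k[t]/(t^p))$. It has a basis $e_{-1},\ldots,e_{p-2}$ with $[e_i,e_j] = (j-i)e_{i+j}$, where $e_i = 0$ for $i$ outside this range.


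\section{The generic stabilizer}\label{sect_stabilizer}

Throughout Sections \ref{sect_stabilizer} to \ref{sect_structure}, $G$ is a connected algebraic group acting faithfully on a variety $X$ of dimension $n$. We set $\fg = \Lie(G)$ and $K = k(X)$, and we fix an algebraic closure $\Omega$ of $K$ containing $\kb$. Since $X$ is geometrically integral, $k$ is algebraically closed in $K$ and $K \otimes_k \kb$ is a subfield of $\Omega$.

\subsection{Equivariant subspaces}

As $G$ is connected, a subspace of $\fg$ is $G$-stable if and only if it is stable under every $G_{(m)}$. Such a subspace is an ideal. The images in $\End(\fg)$ of the distribution algebras of the $G_{(m)}$ form an increasing sequence. We can therefore fix a Frobenius kernel $\Gamma$ of $G$ which has the same stable subspaces in $\fg$ as $G$. Being infinitesimal, $\Gamma$ acts on every open subscheme of $X$, and hence on $K$.

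\begin{definition}
An \emph{equivariant space} is a finite-dimensional $K$-vector space $E$ with a structure of $\Gamma$-module such that the map $K \otimes_k E \to E$ is $\Gamma$-equivariant. An \emph{equivariant subspace} is a $\Gamma$-stable $K$-subspace.
\end{definition}

These are the $\Gamma$-linearized coherent sheaves on $\Spec K$, so they are stable under kernels, cokernels, tensor products and duals. If $U$ is a finite-dimensional $\Gamma$-module over $k$ then $U_K$ is an equivariant space for the diagonal action. The $K$-bilinear bracket of $\fg_K$ is equivariant.

For a $K$-subspace $E$ of $U_K$ we set $E^- = E \cap U$, and we denote by $E^+$ the smallest subspace of $U$ such that $E \subseteq (E^+)_K$.

\begin{lemma}\label{lemma_constant}
\begin{enumerate}
\item If $E$ is equivariant then $E^-$ and $E^+$ are $\Gamma$-stable.
\item Let $N$ be a subspace of $U_\kb$. We have $N_\Omega \subseteq E_\Omega$ if and only if $N \subseteq (E^-)_\kb$, and $E_\Omega \subseteq N_\Omega$ if and only if $(E^+)_\kb \subseteq N$.
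\end{enumerate}
\end{lemma}

\begin{proof}
The space $E^-$ is the kernel of $U \to U_K/E$, and $(U_K/E)\otimes_k \kb$ embeds in $U_\Omega/E_\Omega$. This gives both assertions for $E^-$. They follow for $E^+$ by duality, since $E^+$ is the annihilator of $(E^\perp)^-$.
\end{proof}

\begin{lemma}\label{lemma_solvable}
Let $\fa$ be a Lie algebra over $k$ and $E$ a solvable ideal of $\fa_K$. Then $(E^+)_\kb \subseteq \rad \fa_\kb$.
\end{lemma}

\begin{proof}
The abelian ideals of a given positive dimension in $\fa_\kb/\rad \fa_\kb$ form a closed subscheme of a Grassmannian. It has no $\kb$-point, hence no $\Omega$-point. So $E_\Omega \subseteq (\rad \fa_\kb)_\Omega$ and Lemma \ref{lemma_constant} applies.
\end{proof}

\subsection{The radical}

Let $\fr$ be the largest $G$-stable solvable ideal of $\fg$. We set $\gb = \fg/\fr$ and denote by $R$ the kernel of $G \to \GL(\gb)$. By construction $\gb$ has no nonzero $G$-stable solvable ideal.

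\begin{proposition}\label{prop_radical}
If $p$ is odd then $R$ is the largest solvable normal subgroup of $G$, and $\Lie(R) = \fr$.
\end{proposition}

\begin{proof}
The center of $\gb$ is $G$-stable and abelian, hence zero. So $\Lie(R) = \fr$. Let $N$ be a solvable normal subgroup of $G$. Then $\Lie(N) \subseteq \fr$ and $N$ acts trivially on $\fg/\Lie(N)$, so $N \subseteq R$.

It remains to see that $R$ is solvable, which we check over $\kb$. The $p$-closures of the terms of the derived series of $\fr$ are restricted ideals with abelian successive quotients, so $R_{(1)}$ is solvable by \cite[II.7]{DG}. Each quotient $R_{(m+1)}/R_{(m)}$ embeds in a Frobenius twist of $R_{(1)}$, so every $R_{(m)}$ is solvable. For large $m$ the group $R^\circ/R_{(m)}$ is smooth, and its Lie algebra embeds in a twist of $\fr$. A smooth connected group with solvable Lie algebra is solvable: otherwise the semisimple quotient of its affine part would have $\slt$, which is simple for odd $p$, as a Lie subalgebra. Hence $R^\circ$ is solvable. Finally $R/R^\circ$ is an \'etale normal subgroup of the connected group $G/R^\circ$, so it is central.
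\end{proof}

\subsection{Sandwich elements}

An element $c$ of a Lie algebra $\fa$ is a \emph{sandwich} if $(\ad c)^2 = 0$ and $(\ad c)(\ad y)(\ad c) = 0$ for all $y \in \fa$. For odd $p$ the second condition follows from the first, by expanding $\ad [c,[c,y]] = 0$. We recall the proof of the following standard fact (see \cite{KOS} or \cite[Sect. 2.3]{PS_survey}).

\begin{lemma}\label{lemma_span_sandwiches}
The linear span of the sandwiches is a nilpotent subalgebra.
\end{lemma}

\begin{proof}
Let $c,d$ be sandwiches, and write $C,D,Y$ for $\ad c, \ad d, \ad y$. From $C[D,Y]C=0$ we get $CDYCD = CYDCD = 0$, and symmetrically $DCYDC=0$. It follows that $[C,D]Y[C,D]=0$. Clearly $[C,D]^2=0$, so $[c,d]$ is a sandwich. The operators $\ad c$ thus form a set of nilpotent operators closed under the bracket, and they generate a nilpotent associative algebra by \cite[Ch. II, Th. 1]{JAC}.
\end{proof}

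This span is not an ideal in general, as the Witt algebra shows. The next lemma is where the reducedness of $X$ is decisive.

\begin{lemma}\label{lemma_key}
An equivariant subspace of $\gb_K$ which consists of sandwiches is zero.
\end{lemma}

\begin{proof}
Let $E$ be such a subspace and $N$ the span of the sandwiches of $\gb_\kb$. Being a sandwich is a closed condition defined over $\kb$. By the Nullstellensatz, a linear form vanishing on $N$ vanishes on every sandwich of $\gb_\Omega$. Hence $E_\Omega \subseteq N_\Omega$. By Lemmas \ref{lemma_constant} and \ref{lemma_span_sandwiches}, $E^+$ is a $G$-stable nilpotent ideal of $\gb$. So $E^+=0$.
\end{proof}

\subsection{The isotropy filtration}

The action gives an equivariant $K$-linear map $\fg_K \to \Der_k(K)$. Its kernel $\fh$ is the Lie algebra of the stabilizer of the generic point of $X$, and is an equivariant subalgebra of $\fg_K$. Faithfulness gives $\fh^- = 0$. We set
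\[ r = \dim_K \fg_K/\fh \leq n. \]
This is the rank of the foliation spanned by $\fg$. It does not change when $k$ is replaced with $k_s$ or $\kb$.

We define equivariant subspaces $F_j$ of $\fg_K$ by $F_j = \fg_K$ for $j<0$, $F_0 = \fh$ and
\[ F_{j+1} = \{x \in F_j \mid [x,\fg_K] \subseteq F_j\} \qquad (j \geq 0). \]
The Jacobi identity shows that $[F_i,F_j] \subseteq F_{i+j}$. It also shows that, for $j \geq 0$, iterated brackets embed $F_j/F_{j+1}$ in the space of symmetric $(j+1)$-linear maps from $\fg_K/\fh$ to itself. Therefore
\begin{equation}\label{eq_graded}
\dim F_j/F_{j+1} \leq r\binom{r+j}{j+1} \qquad (j \geq -1),
\end{equation}
where the right-hand side is $r$ for $j=-1$. We denote by $\Fb_j$ the image of $F_j$ in $\gb_K$.

\begin{proposition}\label{prop_short}
We have $\Fb_3=0$. If $p$ is odd then $\Fb_2=0$.
\end{proposition}

\begin{proof}
The sequence $(F_j)$ is eventually constant, and its limit $F_\infty$ is an equivariant ideal of $\fg_K$ contained in $\fh$. Let $I$ be the last term of the derived series of $F_\infty$. It is a perfect ideal of $\fg_K$, hence a $K$-point of the $k$-scheme of ideals of $\fg$ of dimension $\dim I$. The tangent space at this point is $\Hom_{\fg_K}(I,\fg_K/I)$. It vanishes, since $I = [I,I]$ acts trivially on $\fg_K/I$. So this point is isolated, and is defined over a finite extension of $k$ contained in $K$, that is, over $k$. Thus $I = (I^-)_K$ with $I^- \subseteq \fh^- = 0$, and $F_\infty$ is solvable. By Lemmas \ref{lemma_constant} and \ref{lemma_solvable} we get $F_\infty^+ \subseteq \fr$. Hence $\Fb_j = 0$ for large $j$.

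Assume $\gb \neq 0$, and let $s$ be the largest integer such that $\Fb_s \neq 0$. For $c \in \Fb_s$ and $y,z \in \gb_K$ we have
\[ [c,[c,y]] \in \Fb_{2s-1} \qquad \textrm{and} \qquad [c,[y,[c,z]]] \in \Fb_{2s-2}. \]
If $s \geq 3$, or if $s = 2$ and $p$ is odd, then $\Fb_s$ consists of sandwiches. This contradicts Lemma \ref{lemma_key}.
\end{proof}


\section{The dimension of the semisimple quotient}\label{sect_bound}

\subsection{Short gradings}

In this section we assume $p \geq 5$. We say that a graded vector space is \emph{balanced} if its components of degrees $1$ and $-1$ have the same dimension. The radical of a Lie algebra is not always stable under an infinitesimal group. The following proposition provides a substitute.

\begin{proposition}\label{prop_balanced}
Let $\fl = \fl_{-1} \oplus \fl_0 \oplus \fl_1$ be a graded Lie algebra over $K$, generated by $\fl_{-1}$ and $\fl_1$. Assume that $\fl$ is an equivariant space and that $\Gamma$ preserves the bracket and the grading. Then $\fl$ has a nilpotent equivariant graded ideal $\fk$ such that $\fl/\fk$ is balanced.
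\end{proposition}

\begin{proof}
We first work over $\Omega$ and forget about $\Gamma$. For $x \in \fl_\Omega$ homogeneous of degree $\pm 1$ we have $(\ad x)^3=0$. As $p \geq 5$, the maps $\exp(t \ad x)$ are automorphisms of $\fl_\Omega$. Let $H$ be the smooth connected subgroup of $\GL(\fl_\Omega)$ generated by these one-parameter groups and by the cocharacter defining the grading. Then $\ad \fl_\Omega \subseteq \Lie(H)$, and every graded ideal of $\fl_\Omega$ is $H$-stable. Let $U$ be the unipotent radical of $H$ and set
\[ \fu = \{x \in \fl_\Omega \mid \ad x \in \Lie(U)\}, \qquad E = \fl_\Omega/\fu. \]
Then $\fu$ is a graded ideal, and it is nilpotent by Engel's theorem. Moreover $E$ embeds $H$-equivariantly in $\Lie(H/U)$. A graded ideal of $E$ is therefore a submodule of the adjoint representation of the reductive group $H/U$. Choose a maximal torus containing the image of the grading cocharacter. The nonzero weights of such a submodule are roots, they have multiplicity one, and they are permuted by the Weyl group. So they come in opposite pairs. It follows that all graded ideals of $E$, and all their quotients by smaller graded ideals, are balanced.

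\medskip
Next we return to $K$. Let $\pi : \fl \to \fl' = \fl/(\fl \cap \fu)$ be the projection, so that $\fl' \subseteq E$. Let $\mathcal{R} \subseteq \End_K(\fl)$ be the algebra generated by $\ad \fl$ and the projections $\varepsilon_i$ on the $\fl_i$. We claim that every simple subquotient $M$ of the $\mathcal{R}$-module $\fl'$ is balanced.

Indeed $M$ is an $\mathcal{R}$-subquotient of some composition factor $E'$ of the $\mathcal{R}_\Omega$-module $E$. The radical of $\mathcal{R}$ kills $E'$, and each central idempotent of the semisimple quotient of $\mathcal{R}$ acts on $E'$ by $0$ or $1$. So $\mathcal{R}$ acts on $E'$ and on $M$ through the same simple quotient, the algebra of $d \times d$ matrices over some division algebra. If the image of $\varepsilon_i$ in it has rank $d_i$ then
\[ \frac{\dim_K \varepsilon_i M}{\dim_K M} = \frac{d_i}{d} = \frac{\dim_\Omega \varepsilon_i E'}{\dim_\Omega E'}. \]
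Since $E'$ is balanced, so is $M$. Consequently every graded $\fl$-submodule of a finite direct sum of copies of $\fl'$ is balanced.

\medskip
Finally we use the action of $\Gamma$. Let $\fp$ be the maximal ideal of $\OO(\Gamma)$, let $\delta$ denote the coactions on $\fl$ and on $K$, and set
\[ \Phi = (\pi \otimes 1) \circ \delta : \fl \to \fl' \otimes_k \OO(\Gamma). \]
This map preserves brackets and degrees. For $f \in K$ and $x \in \fl$ we have $\Phi(fx) = \delta(f)\Phi(x)$, while $\delta(f) \equiv f$ and $\Phi(x) \equiv \pi(x)$ modulo $\fp$. Hence the subspaces $\fl^j = \Phi^{-1}(\fl' \otimes \fp^j)$ are graded $K$-ideals of $\fl$, and $\fl^j/\fl^{j+1}$ embeds as a graded $\fl$-module over $K$ in $\fl' \otimes_k \fp^j/\fp^{j+1}$. So each $\fl^j/\fl^{j+1}$ is balanced. As $\fp$ is nilpotent, the quotient of $\fl$ by $\fk = \ker \Phi$ is balanced. The ideal $\fk$ is the largest $\Gamma$-submodule of $\fl \cap \fu$, so it is equivariant and nilpotent.
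\end{proof}

\subsection{Lie's bound}

By Proposition \ref{prop_short}, the graded Lie algebra associated with the filtration $(\Fb_j)$ is
\[ \fm = V \oplus \fm_0 \oplus W, \qquad V = \gb_K/\Fb_0, \quad \fm_0 = \Fb_0/\Fb_1, \quad W = \Fb_1. \]

\begin{proposition}\label{prop_bound}
We have $\dim W \leq \dim V$ and $\dim \gb \leq r(r+2)$. If $r \geq 1$ and $\dim \gb = r(r+2)$ then $\fr=0$ and $\fg_\kb \simeq \pgl_{r+1}$.
\end{proposition}

\begin{proof}
We apply Proposition \ref{prop_balanced} to $\fl = V \oplus [V,W] \oplus W$. Define equivariant subspaces of $W$ by $C_0 = \fk \cap W$ and $C_{i+1} = [C_i,[C_i,V]]$. By induction $C_i$ lies in the $i$th derived ideal of $\fk$, so $C_i=0$ for large $i$.

Suppose $C_{i+1}=0$ and let $c \in C_i$, viewed as an element of $\Fb_1 \subseteq \gb_K$. Then $(\ad c)^2$ kills $\Fb_0$ because $\Fb_2=0$, and it induces the zero map $V \to W$. So $c$ is a sandwich of $\gb_K$, and $C_i=0$ by Lemma \ref{lemma_key}. By descending induction $\fk \cap W = 0$. Since $\fl/\fk$ is balanced, $\dim W \leq \dim V$. By \eqref{eq_graded} we have $\dim V \leq r$ and $\dim \fm_0 \leq r^2$, whence the bound.

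\medskip
Assume that equality holds. Then $\dim V = r$, so $\fr_K \subseteq \fh$ and $\fr \subseteq \fh^- = 0$. We extend scalars to $\Omega$. Now $\fm$ is a Lie algebra of polynomial vector fields on $V$, we have $\fm_0 = \gl(V)$, and $W$ is a $\gl(V)$-submodule of dimension $r$ of $\Sym^2V^* \otimes V$. It is stable under $\GL(V)$, because the weights of $\Sym^2V^* \otimes V$ remain distinct modulo $p$ and the elementary nilpotent matrices act with vanishing fourth power.

A weight vector of $W$ either has the weight of a coordinate $x_j$, or is proportional to some $x_ix_j\partial_l$ with $l \notin \{i,j\}$. In the second case its bracket with $x_l\partial_i$ is nonzero and has the weight of $x_j$. By symmetry $W$ has the weights of all the coordinates, so $W \simeq V^*$. The space $\Hom_{\GL(V)}(V^*,\Sym^2V^* \otimes V)$ is a line, so $W$ is spanned by the fields $x_j\sum_i x_i\partial_i$. Thus $\fm \simeq \pgl_{r+1}$.

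Choose $x \in \fh_\Omega$ lifting the element of $\gl(V)$ which defines the grading of $\fm$. The eigenvalues of $\ad x$ are $-1,0,1$, and $\pm 2$ are not among them since $p \geq 5$. So the generalized eigenspaces of $\ad x$ form a grading of $\fg_\Omega$ which splits the filtration. Hence $\fg_\Omega \simeq \pgl_{r+1}$, and the same holds over $\kb$ by the Nullstellensatz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_bound}]
The first assertion follows from Proposition \ref{prop_bound}. The second follows from Proposition \ref{prop_short}, by summing \eqref{eq_graded} over $j \leq 1$ or $j \leq 2$. The third is Proposition \ref{prop_radical}.
\end{proof}


\section{The structure of the semisimple quotient}\label{sect_structure}

Until the end of Section \ref{sect_classif} we assume $p \geq 5$ and $p \geq r+2$. By Proposition \ref{prop_bound} we then have
\begin{equation}\label{eq_small}
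\dim \gb \leq p(p-2) < p^2-2.
\end{equation}
Simple Lie algebras of such a small dimension are known.

\begin{theorem}\label{th_classification}
Over an algebraically closed field of characteristic $p \geq 5$, a simple Lie algebra of dimension less than $p^2-2$ is either the Witt algebra or the Lie algebra of a simple adjoint group. All its derivations are inner.
\end{theorem}

Indeed, by the classification completed by Alexander Premet and Helmut Strade in \cite{PS}, a simple Lie algebra is classical, of Cartan type, or a Melikian algebra. The algebras of the last two kinds other than $\fw$ have dimension at least $p^2-2$ (see \cite{STR} or \cite[Sect. 3]{PS_survey}). So do the algebras $\mathfrak{psl}_{mp}$, which are the only classical simple algebras that are not Lie algebras of adjoint groups. For the derivations, see \cite[Ch. V]{SEL} and \cite[Ch. 7]{STR}.

\subsection{Ideals contained in the stabilizer}

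The radical of $G$ may act with large orbits, so $\Fb_0$ may contain ideals of $\gb$. We control them through the linear isotropy representation.

\begin{lemma}\label{lemma_Lie}
Let $U$ be an $\Omega$-vector space of dimension less than $p$, $\fe$ a subalgebra of $\gl(U)$ and $\fa$ a solvable ideal of $\fe$. Then $\fa$ acts by scalars on each composition factor of the $\fe$-module $U$. In particular any product of $\dim U$ elements of $[\fe,\fa]$ is zero.
\end{lemma}

\begin{proof}
The usual proofs of Lie's theorem, and of the invariance of the weight spaces of an ideal, only divide by dimensions of subspaces. They remain valid in dimension less than $p$. So on each composition factor $\fa$ has a nonzero weight space, which is $\fe$-stable.
\end{proof}

We set $\fj = (\Fb_0)^-$, a $G$-stable ideal of $\gb$. Let $V' = (\fr_K+\fh)/\fh$ be the kernel of $\fg_K/\fh \to V$, so that $\dim V + \dim V' = r$.

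\begin{lemma}\label{lemma_isotropy}
There exists a subalgebra $\fe$ of $\gl(\fg_K/\fh)$ which maps $\fg_K/\fh$ into $V'$, and a surjective morphism $\fe \to \fj_K$ with solvable kernel.
\end{lemma}

\begin{proof}
The space $E = \fj_K \cap \Fb_1$ is an equivariant abelian ideal of $\fj_K$, since $\fj_K \subseteq \Fb_0$ and $\Fb_2 = 0$. By Lemmas \ref{lemma_constant} and \ref{lemma_solvable}, $E^+$ is $G$-stable and solvable. So $E=0$.

Let $\widetilde{\fj}$ be the inverse image of $\fj$ in $\fg$, and $\fe$ the image of $\widetilde{\fj}_K \cap F_0$ in $F_0/F_1 \subseteq \gl(\fg_K/\fh)$. The projection $\widetilde{\fj}_K \cap F_0 \to \fj_K$ is surjective, has solvable kernel, and vanishes on $\widetilde{\fj}_K \cap F_1$ because $E=0$. So it factors through $\fe$. Lastly $[\widetilde{\fj}_K,\fg_K] \subseteq \widetilde{\fj}_K \subseteq \fr_K + \fh$.
\end{proof}

\subsection{Minimal stable ideals}

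A minimal nonzero $G$-stable ideal of $\gb$ is perfect. We shall see that it is absolutely simple. The two possible obstructions, infinitesimal automorphisms and inseparability, both lead to the situation excluded by the next lemma.

\begin{lemma}\label{lemma_no_currents}
Let $A$ be a minimal nonzero $G$-stable ideal of $\gb$. There is no finite filtration $A_\kb = A^0 \supseteq A^1 \supseteq \cdots$, ending with $0$ and satisfying $[A^i,A^j] \subseteq A^{i+j}$, such that
\[ \gr A_\kb \simeq \fs \otimes_\kb B, \]
where $\fs$ is a nonzero perfect Lie algebra in degree $0$, and $B$ is a commutative graded algebra generated by $B_1$ over $B_0 = \kb$ with $B_{p-1} \neq 0$.
\end{lemma}

\begin{proof}
Suppose that such a filtration exists, and let $\sigma \geq p-1$ be the top degree of $B$. The subalgebra $\fa = (\Fb_0 \cap A_K)_\Omega$ has codimension at most $r$ in $A_\Omega$. Let us show that it contains $A^\sigma$.

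Otherwise there is a linear form $\lambda$ on $A_\Omega$ which vanishes on $\fa$ but not on $A^\sigma$. Then $\fa$ is totally isotropic for the alternating form $\beta(x,y) = \lambda([x,y])$. We have $\beta(A^i,A^j)=0$ for $i+j>\sigma$. So the rank of $\beta$ is at least the sum, over $0 \leq i \leq \sigma$, of the ranks of the induced pairings between $\gr^i A_\Omega$ and $\gr^{\sigma-i} A_\Omega$. For each $i$ there exist $b \in B_i$ and $b' \in B_{\sigma-i}$ such that $\lambda$ is nonzero on $\fs \otimes bb'$. As $\fs$ is perfect, $(x,y) \mapsto \lambda([x,y] \otimes bb')$ is a nonzero alternating form, so it has rank at least $2$. Thus $\beta$ has rank at least $2(\sigma+1)$, and $\fa$ has codimension at least $\sigma+1 \geq p$. This is a contradiction.

By Lemma \ref{lemma_constant} we get $A^\sigma \subseteq \fj_\kb$. So $A \cap \fj \neq 0$, and $A \subseteq \fj$ by minimality. With the notations of Lemma \ref{lemma_isotropy}, let $\fe^0$ and $\fe^1$ be the inverse images of $A_\Omega$ and $A^1_\Omega$ in $\fe_\Omega$. Then $\fe^1$ is a solvable ideal of $\fe^0$. By Lemma \ref{lemma_Lie}, and since $r \leq p-1$, every iterated bracket of $p-1$ elements of $[\fe^0,\fe^1]$ is zero. But $[\fe^0,\fe^1]$ maps onto $\gr^1 A_\Omega$, and the iterated brackets of $p-1$ elements of $\gr^1 A_\Omega$ span $(\fs \otimes B_{p-1})_\Omega \neq 0$.
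\end{proof}

\begin{proposition}\label{prop_sum_simple}
The Lie algebra $\gb_\kb$ is a direct sum of $G_\kb$-stable simple ideals, each of which is the Witt algebra or the Lie algebra of a simple adjoint group. In particular $\fr_\kb = \rad \fg_\kb$.
\end{proposition}

\begin{proof}
The largest $G_{k_s}$-stable solvable ideal of $\fg_{k_s}$ is stable under the Galois group, so it equals $\fr_{k_s}$. We may therefore assume $k=k_s$.

It suffices to show that every minimal nonzero $G$-stable ideal $A$ of $\gb$ is absolutely simple. Indeed, \eqref{eq_small} and Theorem \ref{th_classification} then apply to each $A_\kb$. The sum of these ideals is direct and has only inner derivations. So $\gb$ is the direct sum of it and of its centralizer. The centralizer is $G$-stable and contains no minimal ideal, so it is zero.

\medskip
Assume first $k=\kb$. Let $M$ be a maximal proper ideal of $A$, and $\pi : A \to \fs = A/M$ the projection. Since $A$ is perfect, $\fs$ is simple. Let $H$ be the stabilizer of $M$ in $\Gamma$. If $H=\Gamma$ then $M=0$ and we are done, so suppose $H \neq \Gamma$. Consider the morphism of Lie algebras
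\[ \Phi : A \to \fs \otimes \OO(\Gamma), \qquad \Phi(a)(\gamma) = \pi(\gamma a). \]
Its kernel is the largest $\Gamma$-stable subspace of $M$, which is zero. The group $H$ acts on $\fs$, and $\Phi(a)(h\gamma) = h\Phi(a)(\gamma)$. So $\Phi$ takes its values in the space $\mathcal{S}$ of sections of the bundle with fiber $\fs$ associated with the $H$-torsor $\Gamma \to Y = H\backslash\Gamma$. This is a Lie algebra over $\OO(Y)$, free as a module. By \cite[III.3.6.1]{DG} we have
\[ \OO(Y) \simeq k[y_1,\ldots,y_l]/(y_1^{p^{a_1}},\ldots,y_l^{p^{a_l}}) \]
with $l \geq 1$ and all $a_i \geq 1$. Let $\fn$ be the maximal ideal of $\OO(Y)$ and $B$ the associated graded algebra, so that $B_{p-1} \neq 0$. Set $A^j = \Phi^{-1}(\fn^j\mathcal{S})$. Then $A^1 = M$, and $\gr A$ embeds in $\fs \otimes B$.

By the definition of $H$, the coordinates of the elements of $\Phi(M)$ generate the ideal $\fn\OO(\Gamma)$ of $H$. By faithful flatness, their coordinates in a basis of $\mathcal{S}$ generate $\fn$. On the other hand, the image of $M$ in $\fs \otimes \fn/\fn^2$ is an $\fs$-submodule, hence is of the form $\fs \otimes E$ by Schur's lemma. Therefore $E = \fn/\fn^2$. As $\fs \otimes B$ is generated in degrees $0$ and $1$, we get $\gr A = \fs \otimes B$. This contradicts Lemma \ref{lemma_no_currents}, and the proposition is proved over $\kb$.

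\medskip
Now let $k$ be separably closed. Let $M$ be a maximal proper ideal of $A$, and $M'$ a maximal proper ideal of $A_\kb$ containing $M_\kb$. Then $M = M' \cap A$. By the previous case applied to $G_\kb$, the ideal $\fr' = \rad \gb_\kb$ is $G_\kb$-stable and $\gb_\kb/\fr'$ is a direct sum of $G_\kb$-stable simple ideals. The quotient $A_\kb/M'$ is simple and non-abelian, so $M'$ contains $A_\kb \cap \fr'$. Moreover $A_\kb/(A_\kb \cap \fr')$ is a sum of some of these simple ideals, and so is each of its ideals. Hence $M'$ is $G_\kb$-stable. It follows that $M$ is $G$-stable, so $M=0$ and $A$ is simple over $k$.

The centroid of $A$ is then a finite purely inseparable extension $k'$ of $k$, and $A$ is absolutely simple over $k'$ (see \cite[Ch. X]{JAC}). Suppose $k' \neq k$. The ring $\Lambda = k' \otimes_k \kb$ is local. If $k''$ is an intermediate field with $[k':k'']=p$, then $\Lambda$ surjects onto $k' \otimes_{k''} \kb \simeq \kb[y]/(y^p)$. So the maximal ideal $\fn$ of $\Lambda$ satisfies $\fn^{p-1} \neq 0$. The $\fn$-adic filtration of $A_\kb = A \otimes_{k'} \Lambda$ contradicts Lemma \ref{lemma_no_currents}. Hence $k'=k$.
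\end{proof}

\subsection{Classification of the semisimple quotients}\label{sect_classif}

\begin{lemma}\label{lemma_codim}
Let $S = \prod_i S_i$ be a product of simple adjoint groups over $\Omega$ whose Lie algebras $\fs_i$ are simple. If a subalgebra $\fa$ of $\fs = \Lie(S)$ contains no $\fs_i$, then $\codim \fa \geq d(S)$.
\end{lemma}

\begin{proof}
Let $B$ be a Borel subgroup of $S$, with Lie algebra $\fb$. Let $Z$ be the closure of the $B$-orbit of $\fa$ in the Grassmannian of $\fs$. Its points are subalgebras, and it contains a $B$-fixed point $\fa_0$.

Let us show that $\fa_0$ contains no $\fs_i$. Let $\OO$ be the local ring of $Z$ at $\fa_0$, and $\mathcal{A} \subseteq \fs_\OO$ the tautological subalgebra. Let $I \subseteq \OO$ be the smallest ideal such that $\fs_i \subseteq \mathcal{A} + I\fs_\OO$. Given $x,y \in \fs_i$, write $x=a+\xi$ and $y=b+\eta$ with $a,b \in \mathcal{A}$ and $\xi,\eta \in I\fs_\OO$. Then
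\[ [x,y] = [a,b] + [\xi,y] + [x,\eta] - [\xi,\eta] \in \mathcal{A} + I\fs_i + I^2\fs_\OO \subseteq \mathcal{A} + I^2\fs_\OO. \]
Since $\fs_i$ is perfect, $I=I^2$. If $\fs_i \subseteq \fa_0$ then $I \neq \OO$, so $I=0$ by Nakayama's lemma. In that case all the points of $Z$ near $\fa_0$ contain $\fs_i$, and so does $\fa$, a contradiction.

The space $\fb+\fa_0$ is a $B$-stable subalgebra containing $\fb$. As $p \geq 5$, its set of roots is closed, so it is the Lie algebra of a smooth parabolic subgroup $P$. The lowest root space of $\fs_i$ generates $\fs_i$ as a $\fb$-module. So it is not contained in $\fa_0$, and $P$ contains no $S_i$. Thus $\codim \fa = \codim \fa_0 \geq \dim S/P \geq d(S)$.
\end{proof}

\begin{proposition}\label{prop_classical}
Assume $k = \kb$ and $p \geq r+4$. Then $\gb \simeq \Lie(S)$ for a semisimple adjoint group $S$ with $d(S) \leq r$. If $d(S)=r$ then $\fr=0$.
\end{proposition}

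\begin{proof}
We argue by induction on $r$, over all algebraically closed fields of characteristic $p$. If $r=0$ then $\fg=0$. By Proposition \ref{prop_sum_simple} we can write $\gb = \bigoplus_i \fs_i$, and $\fj$ is the sum of the $\fs_i$ for $i$ in some set $J$.

\medskip
We first treat the indices $i \notin J$. Suppose $\fs_i \simeq \fw$. The equivariant subalgebra $\fa = \Fb_0 \cap (\fs_i)_K$ has dimension at least $p-r \geq 4$. The space $\fa^+$ is a nonzero ideal of $\fs_i$, so $\fa$ is not contained in the span of $e_0,\ldots,e_{p-2}$. Filter $\fw_K$ by the spans of the $e_l$ for $l \geq j$. Then the graded subalgebra $\gr \fa$ contains $e_{-1}$. Since $[e_{-1},e_j] = (j+1)e_{j-1}$, it is spanned by $e_{-1},e_0,\ldots,e_j$ for some $j \geq 2$. Since $[e_1,e_j] = (j-1)e_{j+1}$, we must have $j=p-2$. So $\fa = (\fs_i)_K$ and $i \in J$, a contradiction.

Hence $\fs_i = \Lie(S_i)$ for a simple adjoint group $S_i$. The subalgebra $(\Fb_0/\fj_K)_\Omega$ of $\bigoplus_{i \notin J} (\fs_i)_\Omega$ has codimension $\dim V$, and it contains no $(\fs_i)_\Omega$ by Lemma \ref{lemma_constant}. Lemma \ref{lemma_codim} gives
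\begin{equation}\label{eq_first}
\sum_{i \notin J} d(S_i) \leq \dim V.
\end{equation}

We now treat the indices $i \in J$. Let $\fe$ be given by Lemma \ref{lemma_isotropy}, and let $U_1,\ldots,U_m$ be the composition factors of the $\fe_\Omega$-module $V'_\Omega$. By Lemma \ref{lemma_Lie} we get morphisms $\fj_\Omega \to \pgl(U_l)$. Each $\fs_i$ with $i \in J$ has a nonzero image under one of them. Otherwise its inverse image in $\fe_\Omega$ would act by scalars on all the composition factors of $(\fg_K/\fh)_\Omega$, and would be solvable.

Let $\fb_l$ be the image of $\fj_\Omega$ in $\pgl(U_l)$, and $\fb'_l$ the restricted subalgebra which it generates. We have $[\fb'_l,\fb'_l] \subseteq \fb_l$, and the derivations of $\fb_l$ are inner. So $\fb'_l$ is the direct sum of $\fb_l$ and of an abelian ideal. The subgroup of height one of $\PGL(U_l)$ with Lie algebra $\fb'_l$ acts faithfully on $\PP(U_l)$, which has dimension less than $r$. By induction, $\fb_l$ is the Lie algebra of a semisimple adjoint group whose invariant $d$ is at most $\dim U_l - 1$. Hence for $i \in J$ too we have $\fs_i = \Lie(S_i)$, and
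\begin{equation}\label{eq_second}
\sum_{i \in J} d(S_i) \leq \sum_{l=1}^m (\dim U_l-1) = \dim V' - m.
\end{equation}

Set $S = \prod_i S_i$. Adding \eqref{eq_first} and \eqref{eq_second} gives $d(S) \leq r-m$. If $d(S)=r$ then $m=0$, so $V'=0$ and $\fr \subseteq \fh^- = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_structure}]
By Proposition \ref{prop_sum_simple}, the formation of $\fr$, and hence that of $R$, commutes with the extension $\kb/k$. So the first assertion follows from Proposition \ref{prop_radical}.

By Proposition \ref{prop_classical}, $\gb_\kb = \Lie(S')$ for a semisimple adjoint group $S'$ over $\kb$ with $d(S') \leq r \leq n$. The adjoint representation embeds $S'$ in the automorphism group scheme of $\gb_\kb$. It is bijective on Lie algebras, because all derivations are inner. So this group scheme is smooth, with neutral component $S'$. Consequently the neutral component $S$ of the automorphism group scheme of $\gb$ is a semisimple adjoint group over $k$, with $S_\kb = S'$. The action of $G$ on $\gb$ embeds $G/R$ in $S$, and $\fg \to \Lie(S) = \ad \gb$ is surjective. Hence $G/R$ has the same Lie algebra as $S$, that is, it contains $S_{(1)}$. If $d(S)=n$ then $\Lie(R) = \fr = 0$. So $R$ is \'etale, and it is central because $G$ is connected.

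Conversely, let $k = \kb$ and $d(S) \leq n \leq p-4$. The simple factors of $S$ have simple Lie algebras, so $S$ acts faithfully on a flag variety of dimension $d(S)$, and on its product with $\PP^{n-d(S)}$. A connected subgroup containing $S_{(1)}$ has Lie algebra $\Lie(S)$ and acts faithfully on it. By Proposition \ref{prop_radical} it has no non-trivial solvable normal subgroup. The last assertion of the theorem is Example \ref{ex_Witt} below.
\end{proof}

\subsection{Examples in small characteristic}

\begin{example}\label{ex_Witt}
Let $p \geq 5$, and let $A$ be the automorphism group scheme of $D = \Spec k[t]/(t^p)$, so that $\Lie(A) = \fw$. The stabilizer $A_0$ of the origin is a smooth split solvable group of dimension $p-1$. Let $P$ be the stabilizer in $\PGL_{2,k}$ of the subscheme $D$ of $\PP^1_k$. Since $D$ is a fiber of the Frobenius morphism, $\Lie(P) = \slt$. A homography is determined by its restriction to $D$, so $P$ is a subgroup of $A$. It contains the group $\alpha_p$ of translations, and $P \cap A_0$ is a Borel subgroup of $\PGL_{2,k}$.

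The multiplication $A_0 \times \alpha_p \to A$ is an isomorphism of schemes. Therefore
\[ X = A/P \simeq A_0/(P \cap A_0) \]
is a smooth rational variety of dimension $p-3$. The Lie algebra of the kernel of the action of $G = A_{(1)}$ on $X$ is an ideal of $\fw$ contained in $\slt$, hence is zero. So $G$ acts faithfully on $X$, and on $X \times \PP^{n-p+3}$ for every $n \geq p-3$. The group $G$ is simple, and $\fw$ is not the Lie algebra of a semisimple group. By \cite[Sect. 3]{BRI_curves} one may replace $X$ with a projective model.
\end{example}

\begin{remark}
The radical need not be compatible with field extensions when $p$ is small. Let $k'/k$ be purely inseparable of degree $p \geq 3$. The Weil restriction of $\PGL_{2,k'}$ acts faithfully on that of $\PP^1_{k'}$, a variety of dimension $p$. Its Lie algebra is simple over $k$, but has a nonzero radical over $\kb$.
\end{remark}


\section{Curves and surfaces}\label{sect_small}

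\subsection{Subgroups of the plane Cremona group}

A rational action of a finite group scheme is regular on a dense open subscheme (see \cite[Sect. 3]{BRI_curves}), so our results apply to it.

\begin{corollary}\label{cor_surfaces}
Assume $k=\kb$ and $p \geq 5$. The non-commutative simple infinitesimal groups which act faithfully on some surface are:
\begin{enumerate}[label=(\alph*)]
\item the Frobenius kernels of $\PGL_2$ and $\PGL_3$;
\item if $p=5$, the group of height one whose Lie algebra is the Witt algebra.
\end{enumerate}
Each of them has a faithful rational action on $\PP^2$. If $p \geq 7$, the groups $S$ which occur in Theorem \ref{th_structure} for surfaces are $1$, $\PGL_2$, $\PGL_2 \times \PGL_2$ and $\PGL_3$.
\end{corollary}

\begin{proof}
A non-commutative simple infinitesimal group $G$ has height one, and $R=1$. By Proposition \ref{prop_sum_simple}, $\fg$ is a sum of simple ideals. Each of them is restricted, being the centralizer of the others. So $\fg$ is simple, and it has dimension at most $8$ by Theorem \ref{th_bound}. Hence $\fg$ is $\slt$, $\mathfrak{sl}_3$ or $\fw$. The Witt algebra is excluded for $p \geq 7$ by Theorem \ref{th_structure}, and it acts on a rational surface for $p=5$ by Example \ref{ex_Witt}. The last assertion lists the solutions of $d(S) \leq 2$.
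\end{proof}

\subsection{Automorphisms of almost homogeneous curves}

\begin{proof}[Proof of Theorem \ref{th_curves}]
The first assertion is Theorem \ref{th_structure} for $n=1$. We prove the second one. Set $q=p^m$, $e=s-m$, $K=k(C)$ and $G=\Autgp{C}^\circ$. For $0 \leq j \leq s$ set $y_j = y^{p^j}$ and $K_j = k(x,y_j)$. The equation of the curve shows that $K_j = kK^{p^j}$, and that $K_j/k(y_j)$ is separable. Let $C_j$ be the regular projective curve with function field $K_j$. Then $C_0=C$, and $C_s$ is the projective line with coordinate $x$.

\medskip
We first describe $C$. The curve $C_e$ has the equation $y_e^q = b+P(x)$, and it is finite and \'etale over the affine $y_e$-line. In the coordinates $z=1/y_e$ and $w=x/y_e$, the equation reads
\[ 1 = bz^q + wz^{q-1} + a_1w^pz^{q-p} + \cdots + a_mw^q. \]
The polynomial $a_mw^q-1$ is irreducible, since $a_m \notin k^p$. So this chart is regular along $z=0$, where it has a single point, with uniformizer $z$. Let $\Fr^e : \PP^1_k \to \PP^1_k$ be the map $y \mapsto y_e$. The fiber product $C_e \times_{\PP^1_k} \PP^1_k$ is \'etale over the affine $y$-line, and is given at infinity by an Eisenstein equation over $C_e$. So it is regular and equals $C$. By the Jacobian criterion its point at infinity is not smooth.

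Three groups act on $C$, compatibly with their actions on the $y$-line:
\begin{itemize}
\item the Frobenius kernel $(\PGL_{2,k})_{(e)}$, acting on the second factor of the fiber product;
\item the group $\mu_{p^s}$, which multiplies $y$ by scalars and fixes $x$, and which visibly preserves both charts of $C_e$;
\item the form $U$ of $\G_{a,k}$ with equation $y^{p^s} = P(x)$, whose action by translations extends to $C$ by \cite[Sect. 2.3]{LAU}.
\end{itemize}
Their images in $\PGL_{2,k}$ generate $Q = (\Fr^e)^{-1}(\G_{a,k} \rtimes \mu_q)$.

\medskip
In particular $\fg$ contains the algebra $\slt$ spanned by $\partial$, $y\partial$ and $y^2\partial$, where $\partial = d/dy$. By Theorem \ref{th_structure} we have $\fg = \slt$, and the adjoint action gives a morphism $\rho : G \to \PGL_{2,k}$ with \'etale kernel. The group $G$ preserves the smooth locus of $C$, and the map sending a point of this locus to its isotropy subalgebra is equivariant. This map is $y$, followed by the embedding of $\PP^1_k$ as the variety of Borel subalgebras. So $y$ is equivariant for $\rho$. Hence $\ker \rho$ acts trivially on $k(y)$, and it equals the Galois group $\ker P \subseteq U$ of $K/k(y)$. It remains to show that the image $Q'$ of $\rho$, which contains $Q$, equals $Q$.

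The Frobenius kernels of $G$ and of $Q'$ are identified by $\rho$. They preserve $\OO_{C_j} = \OO_C \cap K_j$, and act on it through their images under $\Fr^j$. So every vector field on the $y_j$-line which belongs to $\Lie(\Fr^j(Q'))$ lifts to a regular vector field on $C_j$.

The field $y_e^2\, d/dy_e$ sends $w$ to $-x$, so it is not regular on $C_e$. Therefore $\Lie(\Fr^e(Q'))$ is the Lie algebra of $\G_{a,k} \rtimes \G_{m,k}$. As $\Fr^e(Q')$ normalizes this Borel subalgebra, we have $\Fr^e(Q') = \G_{a,k} \rtimes D$ for a connected subgroup $D$ of $\G_{m,k}$ containing $\mu_q$. If $D \neq \mu_q$ then $D$ contains $\mu_{pq}$, and $\Lie(\Fr^s(Q'))$ contains
\[ y_s\frac{d}{dy_s} = (b+P(x))\frac{d}{dx}. \]
This field has a pole at infinity on $C_s = \PP^1_k$, since $q>2$. Hence $D=\mu_q$ and $Q'=Q$.
\end{proof}


\begin{thebibliography}{99}

\bibitem{BLO} R.~E. Block, \emph{Determination of the differentiably simple rings with a minimal ideal}, Ann. of Math. (2) \textbf{90} (1969), 433--459.

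\bibitem{BM} E.~Bombieri and D.~Mumford, \emph{Enriques' classification of surfaces in char.~$p$, III}, Invent. Math. \textbf{35} (1976), 197--232.

\bibitem{BRI_curves} M.~Brion, \emph{Actions of finite group schemes on curves}, arXiv:2207.08209.

\bibitem{BS} M.~Brion and S.~Schr\"oer, \emph{The inverse Galois problem for connected algebraic groups}, revised version, May 2024.

\bibitem{DG} M.~Demazure and P.~Gabriel, \emph{Groupes alg\'ebriques, Tome I}, Masson and North-Holland, 1970.

\bibitem{GOU} B.~Gouthier, \emph{Infinitesimal rational actions}, arXiv:2312.01765.

\bibitem{HS} C.~Hilario and S.~Schr\"oer, \emph{Generalizations of quasielliptic curves}, arXiv:2303.12324.

\bibitem{JAC} N.~Jacobson, \emph{Lie algebras}, Interscience, 1962.

\bibitem{KN} S.~Kobayashi and T.~Nagano, \emph{On filtered Lie algebras and geometric structures I}, J. Math. Mech. \textbf{13} (1964), 875--907.

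\bibitem{KOS} A.~I. Kostrikin, \emph{Around Burnside}, Springer, 1990.

\bibitem{LAU} B.~Laurent, \emph{Almost homogeneous curves over an arbitrary field}, arXiv preprint, March 2017.

\bibitem{PS_survey} A.~Premet and H.~Strade, \emph{Classification of finite dimensional simple Lie algebras in prime characteristics}, arXiv:math/0601380.

\bibitem{PS} A.~Premet and H.~Strade, \emph{Simple Lie algebras of small characteristic VI. Completion of the classification}, J. Algebra \textbf{320} (2008), 3559--3604.

\bibitem{RUS} P.~Russell, \emph{Forms of the affine line and its additive group}, Pacific J. Math. \textbf{32} (1970), 527--539.

\bibitem{ST} S.~Schr\"oer and N.~Tziolas, \emph{The structure of Frobenius kernels for automorphism group schemes}, arXiv:2105.07860.

\bibitem{ST2} S.~Schr\"oer and N.~Tziolas, \emph{Surfaces of general type and $\mathfrak{sl}_2$-triples}, arXiv:2601.03691.

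\bibitem{SEL} G.~B. Seligman, \emph{Modular Lie algebras}, Springer, 1967.

\bibitem{STR} H.~Strade, \emph{Simple Lie algebras over fields of positive characteristic I. Structure theory}, 2nd ed., De Gruyter, 2017.

\end{thebibliography}

\end{document}
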